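# Scattering for the defocusing energy critical wave equation outside several convex obstacles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite energy solution of the defocusing quintic wave equation, with Dirichlet boundary condition, scatters outside a finite union of strictly convex bodies in $\mathbb R^3$ satisfying Ikawa's conditions. This covers any two disjoint strictly convex bodies, as well as configurations of three or more, where the trapped rays form a chaotic set. The main step is a rigidity theorem that uses no Morawetz estimate and allows the linear local energy decay to lose derivatives.

## 1. Introduction

Let $\Theta\subset\mathbb R^3$ be a compact set with smooth boundary and connected complement $\Omega$. This paper concerns the long time behavior of real solutions to
$$
\Box u+u^5=0\ \text{ in }\mathbb R\times\Omega,\qquad u|_{\partial\Omega}=0,\qquad \vec u(0)\in\mathcal H:=\dot H^1_0(\Omega)\times L^2(\Omega), \tag{1.1}
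$$
where $\Box=\partial_t^2-\Delta$ and $\vec u=(u,u_t)$. The flow conserves the energy
$$
E(\vec u)=\int_\Omega \tfrac12|\nabla u|^2+\tfrac12u_t^2+\tfrac16u^6\,dx .
$$
In the whole space, the scaling $u\mapsto\lambda^{1/2}u(\lambda t,\lambda x)$ preserves both the equation and $E$, so the problem is energy critical.

When $\Theta=\emptyset$, global existence is due to Struwe [St], Grillakis [Gr] and Shatah–Struwe [ShS], and scattering to Bahouri–Shatah [BS] and Bahouri–Gérard [BG]. Global existence was extended to convex obstacles by Smith–Sogge [SmS] and to general domains by Burq–Lebeau–Planchon [BLP]. Scattering was proved for star-shaped obstacles by Blair–Smith–Sogge [BSS], and for certain illuminated obstacles by Abou Shakra [AS] and Lafontaine [La1]. These scattering proofs rest on Morawetz multipliers, which cannot exist if some billiard ray is periodic.

The only large data scattering theorem for a trapping obstacle that we know of is due to Lafontaine and Laurent [LL]. They treat two strictly convex bodies, provided that the line carrying the periodic ray meets both boundaries only at right angles. Their multiplier has the right sign away from a small neighborhood of that ray. For a much wider class of obstacles, they reduce scattering to the nonexistence of solutions with pre-compact trajectory, and leave that question open.

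We answer it for the standard model of unstable trapping. Let $\Theta=\Theta_1\cup\dots\cup\Theta_N$, where the $\Theta_i$ are disjoint compact convex bodies whose boundaries are smooth and have positive principal curvatures. For a periodic ray $\gamma$, let $d_\gamma$ be its length. Let $\lambda_\gamma=|\mu_\gamma\mu_\gamma'|^{1/2}$, where $\mu_\gamma,\mu'_\gamma$ are the eigenvalues of its linearized Poincaré map of modulus less than one. *Ikawa's conditions* [Ik2] are:

- **(I1)** For distinct $i,j,k$, the convex hull of $\Theta_i\cup\Theta_j$ does not meet $\Theta_k$.
- **(I2)** For some $\alpha>0$, $\sum_\gamma\lambda_\gamma d_\gamma e^{\alpha d_\gamma}<\infty$, where the sum runs over primitive periodic rays.

Both are automatic when $N=2$. They also hold for any number of sufficiently small balls with given centers, no three of which are collinear. If $N\ge3$, there are uncountably many trapped rays.

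**Theorem 1.1 (Main Theorem).** *Let $\Theta$ be a union of $N\geq 2$ strictly convex bodies as above, satisfying (I1) and (I2). There is a nondecreasing function $C(\cdot)$ such that every solution of (1.1) satisfies*
$$
\|u\|_{L^5(\mathbb R;L^{10}(\Omega))}\le C(E(\vec u)).
$$
*In particular, there are solutions $v_\pm$ of the linear Dirichlet problem with $\|\vec u(t)-\vec v_\pm(t)\|_{\mathcal H}\to0$ as $t\to\pm\infty$.*

The main step sees the obstacle only through two linear estimates. Let $S(t)=e^{t\mathcal A}$ be the unitary Dirichlet wave group on $\mathcal H$, where $\mathcal A(f_0,f_1)=(f_1,\Delta f_0)$. Let $\mathcal H(B_R)$ denote the energy seminorm over $\Omega\cap\{|x|<R\}$.

- **(S)** Solutions of the linear Dirichlet problem satisfy $\|v\|_{L^5(\mathbb R;L^{10}(\Omega))}\lesssim\|\vec v(0)\|_{\mathcal H}$.
- **(D)** For each $R$ there are $C,c>0$ such that every $f\in\operatorname{Dom}\mathcal A$ supported in $B_R$ satisfies
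$$
\|S(t)f\|_{\mathcal H(B_R)}\le Ce^{-c|t|}\big(\|f\|_{\mathcal H}+\|\mathcal Af\|_{\mathcal H}\big).
$$

**Theorem 1.2 (Rigidity).** *Let $\Theta$ be any smooth compact obstacle with connected complement for which (S) and (D) hold. If $u_c$ solves (1.1) and $\{\vec u_c(t):t\in\mathbb R\}$ is pre-compact in $\mathcal H$, then $u_c\equiv0$.*

**Remark 1.3.** The loss of a derivative in (D) is the central difficulty. Some loss is forced by trapping [Ral], while a solution of the critical problem (1.1) has a priori no regularity to spare.

**Remark 1.4.** To pass from Theorem 1.2 to Theorem 1.1 we quote three results. These are Ikawa's decay estimate, Lafontaine's Strichartz estimates, and the reduction of Lafontaine and Laurent. They are stated as Propositions 2.2, 2.1 and 3.1. The last two are cited from their arXiv versions.

### 1.1. Comments on the proof

*Additional regularity.* Our starting point is an argument of Dodson, Lawrie, Mendelson and Murphy [DLMM] for energy subcritical waves on $\mathbb R^{1+3}$. It builds on the double Duhamel trick of [CKSTT, KV]. A solution with pre-compact trajectory equals both its future and its past Duhamel integral. In [DLMM] each integral is divided into a time slab **A**, the exterior **B** of a light cone, where the solution is small, and the interior **C** of that cone. The two interior pieces are orthogonal by the sharp Huygens principle, so neither has to be small. For solutions traveling at the speed of light, they lengthen the slab with the frequency and control it by long-time Strichartz estimates, a tool introduced in [Do].

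With an obstacle the Huygens principle fails. Using the decomposition of Lax and Phillips [LP], we show that the two interior pieces are nonetheless almost orthogonal at frequencies up to $L$, once the slab has length about $\log L$. A long-time Strichartz estimate controls the solution on such slabs. Logarithmic time scales play a related role in the linear theory [BGH, La2].

Frequencies far above $L$ have not escaped by that time. We therefore work in a norm that behaves like $\dot H^1\times L^2$ below frequency $L$ and like $L^2\times\dot H^{-1}$ above it. By duality, small potentials are perturbative in both spaces. The outcome, in Section 4, is that $u_c$ is bounded and Hölder continuous in time.

*Rigidity.* No monotonicity formula is available, so we use unique continuation. In Section 5 we put an invariant measure on the closure of the trajectory. The wave equation then becomes a Helmholtz equation with values in a Hilbert space. The Carleman method for excluding embedded eigenvalues [Hö, §14.7] produces a solution in this closure that is static outside a ball. See [ASS] for related uniqueness results from infinity.

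In Section 6 we show that this solution is analytic in time, hence static everywhere, hence zero. The idea of proving analyticity in time in order to apply unique continuation comes from Hale–Raugel [HR] and Joly–Laurent [JL1, JL2]; see also [LLo].

## 2. Preliminaries

### 2.1. Notation and inequalities

Fix $R_0\ge4$ with $\Theta\subset B_{R_0}$. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $\mathcal H$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. Extension by zero embeds $\mathcal H$ isometrically in $\dot H^1\times L^2(\mathbb R^3)$, where the free wave group $S_0(t)$ acts.

Let $D$ be the square root of the Dirichlet operator $-\Delta$, acting on pairs componentwise. Then $\|\mathcal Af\|=\|Df\|$. We write $\mathcal H^0=L^2\times\dot H^{-1}$, with norm $\|D^{-1}f\|$, and
$$
Y(I)=L^5(I;L^{10}(\Omega)),\qquad Z(I)=L^{5/4}(I;L^{5/2}(\Omega)).
$$
The inequality $\|f\|_{L^\infty}^2\lesssim\|f\|_{L^6}\|\nabla f\|_{L^6}$ and elliptic regularity give, for $f\in\dot H^1_0(\Omega)$,
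$$
\|f\|_{L^\infty}\lesssim\|\nabla f\|_{L^2}^{1/2}\big(\|\Delta f\|_{L^2}+\|\nabla f\|_{L^2}\big)^{1/2}. \tag{2.1}
$$

Fix $0\le\rho\in C_c^\infty((-1,1))$ with $\int\rho=1$. We denote mollification in time by
$$
z^h(t)=\int\rho(s)z(t+hs)\,ds,\qquad 0<h\le1 .
$$

As in [DLMM], we need a frequency cutoff that respects supports. For $L\ge1$ set
$$
J_L=\int_0^1e^{-s}S(s/L)\,ds .
$$
This operator commutes with $S(t)$ and enlarges supports by at most $1$. Since $\big|\int_0^1e^{-s+is\tau}ds\big|\simeq\langle\tau\rangle^{-1}$, the spectral theorem gives
$$
\|J_Lf\|\simeq\|\langle D/L\rangle^{-1}f\|,\qquad \|\mathcal AJ_Lf\|\lesssim L\|f\|,\qquad \|J_Lf\|\lesssim L\|f\|_{\mathcal H^0}. \tag{2.2}
$$

### 2.2. Strichartz estimates and local energy decay

**Proposition 2.1** ([La1] for $N=2$, [La2] in general). *Under the hypotheses of Theorem 1.1, solutions of the linear Dirichlet problem satisfy $\|v\|_{L^p(\mathbb R;L^q(\Omega))}\lesssim\|\vec v(0)\|$ for $(p,q)=(5,10)$ and $(4,12)$.*

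**Proposition 2.2** ([Ik1, Ik2]). *Under the hypotheses of Theorem 1.1, there is an integer $m$ with the following property. For each $R$ there are $C,c>0$ such that*
$$
\|S(t)f\|_{\mathcal H(B_R)}\le Ce^{-c|t|}\|f\|_{H^{m+1}\times H^m}
$$
*for all smooth $f$ that are supported in $B_R$ and satisfy the compatibility conditions of all orders.*

Proposition 2.2 implies (D). Indeed, for $f$ as in (D), put $f^h=\int\rho(s)S(hs)f\,ds$. This is admissible in Proposition 2.2 with radius $R+1$, and
$$
\|f^h\|_{H^{m+1}\times H^m}\lesssim h^{-m}\|f\|,\qquad \|f-f^h\|\le h\|\mathcal Af\|.
$$
It remains to take $h=e^{-c|t|/(m+1)}$.

By Minkowski's inequality and by duality, respectively, (S) implies
$$
\|z\|_{Y(I)}\lesssim\|\vec z(t_0)\|+\|\Box z\|_{L^1(I;L^2)},\qquad t_0\in I, \tag{2.3}
$$
$$
\Big\|\int_IS(-t)(0,F(t))\,dt\Big\|_{\mathcal H^0}\lesssim\|F\|_{L^{5/4}(I;L^{10/9})}. \tag{2.4}
$$
The constants do not depend on $I$.

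### 2.3. Perturbative theory

A solution of (1.1) is a function with $\vec u\in C(\mathbb R;\mathcal H)$ and $u\in Y(I)$ for compact $I$ that satisfies Duhamel's formula. Each datum has a unique global solution [BLP], and we write $\Phi_t$ for the flow. For compact $I$, the solution depends continuously on its data in $C(I;\mathcal H)$ and in $Y(I)$.

The next lemma shows that small potentials are perturbative in the norm $\|J_L\cdot\|$, uniformly in $L$.

**Lemma 2.3.** *Assume (S), and let $\|V\|_{Z(\mathbb R_+)}$ be sufficiently small. For $f\in\mathcal H$ and $G\in L^1(\mathbb R_+;L^2)$, the Dirichlet problem $\Box z+Vz=G$, $\vec z(0)=f$, has a solution in $Y(\mathbb R_+)$. It is unique among solutions that lie in $Y$ locally in time. For all $L\ge1$,*
$$
\Big\|J_L\int_0^\infty S(-t)(0,Vz)\,dt\Big\|\lesssim\|V\|_Z\big(\|J_Lf\|+\|G\|_{L^1L^2}\big).
$$

*Proof.* We have $\|Vz\|_{L^1L^2}\le\|V\|_Z\|z\|_Y$. With (2.3), this gives existence, uniqueness, and
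$$
\|Vz\|_{L^1L^2}\lesssim\|V\|_Z(\|f\|+\|G\|_{L^1L^2}).
$$
By linearity and (2.2), this handles the contributions of $G$ and of $1_{D\le L}f$.

Suppose then that $G=0$ and $f=1_{D>L}f$, so that $L\|f\|_{\mathcal H^0}\lesssim\|J_Lf\|$. Since $z(0)\in L^2$ and $z_t\in L^\infty L^2$, the norm $\|z(t)\|_{L^2}$ is locally bounded. Combine (2.4) with
$$
\|Vz\|_{L^{5/4}L^{10/9}}\le\|V\|_Z\|z\|_{L^\infty L^2}.
$$
We first obtain $\|z\|_{L^\infty L^2}\lesssim\|f\|_{\mathcal H^0}$. It follows that the integral in the statement has $\mathcal H^0$ norm $\lesssim\|V\|_Z\|f\|_{\mathcal H^0}$. The last inequality in (2.2) finishes the proof. ∎

## 3. Concentration compactness and the reduction of Theorem 1.1

Let $X_t(x,\xi)$ be the position at time $t$ of the unit speed generalized ray issued from $x\in\overline\Omega$ in the direction $\xi\in\mathbb S^2$. The following result carries out the concentration compactness step of the Kenig–Merle method [KM] outside an obstacle.

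**Proposition 3.1** ([LL, Theorem 1.6]). *Assume that $\partial\Omega$ is smooth and compact, and that the following hold.*

1. *For all $x,y\in\overline\Omega$ and $t>0$, the set $\{\xi:X_t(x,\xi)=y\}$ has measure zero.*
2. *For each $x\in\overline\Omega$ there are closed sets $V_1\supset V_2\supset\cdots$ in $\mathbb S^2$ with $|V_n|\to0$ and the following property. For all $R,n$ there is $T$ such that $X_t(x,\xi)\notin B_R$ whenever $\xi\notin V_n$ and $|t|\ge T$.*
3. *The global Strichartz estimate for data in $\mathcal H$ holds for $(p,q)=(5,10)$, and for one more pair with $\frac1p+\frac3q=\frac12$ and $10<q<\infty$.*

*If (1.1) has no nonzero solution whose trajectory over $\mathbb R$ is pre-compact in $\mathcal H$, then the conclusion of Theorem 1.1 holds.*

Conditions 1 and 2 are checked in [LL] for two bodies. We need them for all $N$.

**Lemma 3.2.** *Conditions 1 and 2 hold under the hypotheses of Theorem 1.1.*

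*Proof of Theorem 1.1, assuming Theorem 1.2 and Lemma 3.2.* Propositions 2.1 and 2.2 give condition 3, (S) and (D). Theorem 1.2 and Lemma 3.2 then supply the remaining hypotheses of Proposition 3.1. ∎

### 3.1. Analysis of the rays

Outside strictly convex bodies, generalized rays are billiard trajectories that go straight through tangencies, and $X_t(x,\xi)$ is continuous in $\xi$. If $x\in\partial\Omega$, a direction pointing into $\Theta$ is first reflected, so it suffices to consider the other directions. The *itinerary* of a ray lists the bodies at which it is transversally reflected.

We use two standard facts about dispersing billiards; see [Si, Ik2]. Denote the reflection points of a ray by $q_j$, and the direction and length of the segment leaving $q_j$ by $e_j$ and $\ell_j$.

First, consider a convex wave front moving along the ray. Its curvature operators $M_j\geq 0$ on $e_j^\perp$, taken just after reflection, obey
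$$
M_{j+1}=U_{j+1}M_j(1+\ell_jM_j)^{-1}U_{j+1}+P(q_{j+1},e_{j+1}). \tag{3.1}
$$
Here $U_{j+1}$ is the reflection in the tangent plane at $q_{j+1}$. For nontangential $e$, the operator $P(q,e)$ is smooth in $(q,e)$ and positive definite on $e^\perp$. The area element of the front is unchanged by reflections and is multiplied by $\det(1+\ell_jM_j)$ along the $j$th segment.

Second, under (I1), every cyclic word with no two equal adjacent letters is the itinerary of a periodic ray $\gamma$. Along it, (3.1) has a positive periodic solution, and the product of the factors $\det(1+\ell_jM_j)$ over one period is $\lambda_\gamma^{-2}$.

*Proof of Lemma 3.2.* Consider two rays with the same itinerary, and mark the second with primes. Let $\nu$ be the outer normal to $\Theta$, so that $e_j-e_{j-1}=2\cos\vartheta_j\,\nu(q_j)$ with $\cos\vartheta_j>0$. Set
$$
Q_j=(q_j-q_j')\cdot(e_j-e_j').
$$
Free flight gives
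$$
(q_{j+1}-q_{j+1}')\cdot(e_j-e_j')=Q_j+\tfrac12(\ell_j+\ell_j')|e_j-e_j'|^2. \tag{3.2}
$$
Strict convexity gives $\nu(q)\cdot(q-q')\ge c|q-q'|^2$ for $q,q'$ on the same body. Hence
$$
Q_{j+1}\ge(q_{j+1}-q_{j+1}')\cdot(e_j-e_j')+c\cos\vartheta_{j+1}\,|q_{j+1}-q_{j+1}'|^2. \tag{3.3}
$$

*Condition 1.* Suppose both rays start at $q_0=x$ and, after $n$ reflections, arrive at $q_{n+1}=y$. Then $Q_0=0$, and the left side of (3.2) vanishes for $j=n$. Summing (3.2) and (3.3) forces $e_0=e_0'$. There are countably many finite itineraries, so the set in condition 1 is countable.

*Condition 2.* Fix $x$. Let $\mathcal T$ be the set of directions whose forward ray is bounded. If $R>\max(R_0,|x|)$, a ray that has left $\overline B_R$ never returns. So $\mathbb S^2\setminus\mathcal T$ is the increasing union of the open sets $\{\xi:|X_T(x,\xi)|>R\}$, $T>0$.

It is therefore enough to prove $|\mathcal T|=0$. One then takes $V_n$ to be the closed $\frac1n$-neighborhood of $\mathcal T\cup(-\mathcal T)$ and uses compactness.

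Discard the null set of directions whose first segment is tangent to a body. By (I1) and compactness, trapped rays satisfy $\cos\vartheta_j\ge c$ for $j\ge2$. By (3.1), they also satisfy $c\le M_j\le C$ for $j\ge2$.

Let $\mathcal T_I\subset\mathcal T$ consist of the directions whose itinerary begins with $I=(i_1,\dots,i_n)$. As shown above, the map $\xi\mapsto q_n$ is injective on $\mathcal T_I$. The area formula then gives
$$
|\mathcal T_I|\lesssim_x\ \sup_{\mathcal T_I}\ \prod_{j=1}^{n-1}\det(1+\ell_jM_j)^{-1}. \tag{3.4}
$$
If $N=2$, there are only two words $I$ and the right side tends to zero as $n\to\infty$.

Let $N\ge3$, and take $n$ to be a large prime. Change $i_n$ if necessary so that it differs from $i_1$ and $i_{n-1}$. Let $\gamma$ be a periodic ray with the resulting itinerary. It is primitive, since $n$ is prime. We compare it with a ray from $\mathcal T_I$.

Put $\varepsilon_j=|e_j-e_j'|+|q_{j+1}-q_{j+1}'|$. By (3.2) and (3.3),
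$$
Q_{j+1}-Q_j\gtrsim\varepsilon_j^2\gtrsim|Q_j|,\qquad 1\le j\le n-2 .
$$
The $Q_j$ are bounded, so $|Q_j|\lesssim\kappa^j+\kappa^{n-j}$ for some $\kappa<1$. Thus $\sum_j\varepsilon_j\lesssim1$.

Next we use the identity
$$
M(1+\ell M)^{-1}-M'(1+\ell M')^{-1}=(1+\ell M)^{-1}(M-M')(1+\ell M')^{-1}.
$$
Regard the curvature operators as $3\times3$ matrices, and rotate $e_j'$ onto $e_j$ at a cost $O(\varepsilon_j)$. Then (3.1) gives, for some $\kappa'<1$ and $2\le j\le n-3$,
$$
|M_{j+1}-M_{j+1}'|\le\kappa'|M_j-M_j'|+C(\varepsilon_{j-1}+\varepsilon_j+\varepsilon_{j+1}).
$$
Hence $\sum_{j=2}^{n-2}(|M_j-M_j'|+|\ell_j-\ell'_j|)\lesssim1$, and (3.4) yields $|\mathcal T_I|\lesssim\lambda_\gamma^2\le\lambda_\gamma$.

Each $\gamma$ arises from at most $2Nn\lesssim d_\gamma$ words $I$. So $|\mathcal T|\lesssim\sum d_\gamma\lambda_\gamma$, where the sum is over primitive periodic rays with $n$ reflections. By (I2), this tends to zero as $n\to\infty$. ∎

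### 3.2. Solutions with the compactness property

The rest of the paper proves Theorem 1.2, and we assume only (S) and (D). Let $K$ be the closure of $\{\vec u_c(t)\}$ in $\mathcal H$. It is compact and invariant under the flow, and $E$ is constant on it. A *solution in $K$* is a solution with data in $K$. Implicit constants may depend on $K$, but not on the particular solution or on time.

For a solution $u$ in $K$ and $|h|\le1$, set $w_h=u(\cdot+h)-u$ and $V_h=\sum_{i=0}^4u(\cdot+h)^iu^{4-i}$. Then
$$
\Box w_h+V_hw_h=0,\qquad |V_h|\le5\big(u^4+u(\cdot+h)^4\big),\qquad \|w_h(t)\|_{L^2}\lesssim|h|. \tag{3.5}
$$
Define
$$
\omega(k)=\sup\|\vec w_h(t)\|,\qquad \sigma(k,T)=\sup\|w_h\|_{Y(I)},
$$
where the suprema are over solutions in $K$, $|h|\le k$, $t\in\mathbb R$ and $|I|\le T$.

**Lemma 3.3.** *Solutions in $K$ have the following properties.*

(a) *$\|u\|_{Y(I)}\lesssim1$ for $|I|\le2$, and $\omega(k)+\sigma(k,1)\to0$ as $k\to0$.*

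(b) *For each $\eta>0$ there is $R(\eta)\ge R_0+1$ with the following property. For every $t_0$, the solution $u$ agrees on $\{|x|>R(\eta)+|t-t_0|\}$ with a function $v$ on $\mathbb R^{1+3}$ satisfying*
$$
\|\vec v(t_0)\|_{\dot H^1\times L^2}+\|\Box v\|_{L^1L^2}+\|v\|_{L^5L^{10}}\le\eta .
$$

(c) *$\int_0^\tau S(-t)(0,V_hw_h)\,dt\rightharpoonup\vec w_h(0)$ weakly in $\mathcal H$, both as $\tau\to\infty$ and as $\tau\to-\infty$.*

(d) *$\|\mathcal A\vec u^{\,h}(t)\|\lesssim h^{-1}$ and $\|u^h(t)\|_{L^\infty}\lesssim h^{-1/2}$.*

*Proof.* Part (a) follows from continuous dependence and the compactness of $K$.

For (b), cut $\vec u(t_0)$ off smoothly to $|x|\ge R/2$, leaving it unchanged for $|x|\ge R$. By compactness, the result is uniformly small for large $R$. Let $v$ be the corresponding small solution of the quintic equation in $\mathbb R^{1+3}$, and use finite speed of propagation.

By (D) and density, $S(t)g\rightharpoonup0$ as $|t|\to\infty$ for each $g\in\mathcal H$. Since $K$ is compact, $\langle\vec w_h(\tau),S(\tau)g\rangle\to0$. Duhamel's formula now gives (c).

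Finally, $\mathcal A\vec u^{\,h}=\partial_t\vec u^{\,h}+(0,(u^5)^h)$. Both terms are $O(h^{-1})$ in $\mathcal H$, the second by (a). With (2.1), this proves (d). ∎

## 4. Additional regularity

In this section we prove the following proposition.

**Proposition 4.1 (Additional regularity).** *Solutions in $K$ are continuous and uniformly bounded on $\mathbb R\times\Omega$. Moreover, for $|h|\le1$,*
$$
\|\vec w_h(t)\|\lesssim|h|^{3/4},\qquad \|w_h(t)\|_{L^\infty}\lesssim|h|^{1/4}.
$$

We deduce it from a frequency localized estimate, which is proved by the double Duhamel argument.

**Proposition 4.2.** *For all $L\ge1$ and $|h|\le1$, we have $\|J_L\vec w_h(t)\|\lesssim L^{1/12}|h|+L^{-1}$.*

*Proof of Proposition 4.1, assuming Proposition 4.2.* The function $u^h-u$ is an average of the $w_{h'}$ with $|h'|\le h$. By (2.2) and Lemma 3.3(d),
$$
\|1_{[L,2L]}(D)\vec u\|\lesssim\|J_L(\vec u-\vec u^{\,h})\|+L^{-1}\|\mathcal A\vec u^{\,h}\|\lesssim L^{1/12}h+L^{-1}h^{-1}.
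$$
Taking $h=L^{-1/2}$ and summing dyadically gives $\|1_{D>L}\vec u\|\lesssim L^{-1/3}$. Hence
$$
\|\vec w_h\|\lesssim L^{1/12}|h|+L^{-1/3}
$$
for all $L\geq 1$. The choice $L=|h|^{-3}$ proves the first estimate.

Let $y_h=u^{h/2}-u^h$. Then $\|\nabla y_h\|_{L^2}\lesssim h^{3/4}$ and $\|\Delta y_h\|_{L^2}\lesssim h^{-1}$. By (2.1), $\|y_h\|_{L^\infty}\lesssim h^{-1/8}$. Interpolation with $L^6$ gives $\|y_h\|_{L^{10}}\lesssim h^{2/5}$. Summing over dyadic $h$, we find $u\in L^\infty_tL^{10}_x$. Consequently,
$$
\|\Delta u^h\|_{L^2}\le\|\partial_t(u_t)^h\|_{L^2}+\|(u^5)^h\|_{L^2}\lesssim h^{-1/4}.
$$
A second use of (2.1) shows that $y_h$ and $u^h(\cdot\pm h)-u^h$ are $O(h^{1/4})$ in $L^\infty$. The functions $u^h$ are continuous, so the remaining claims follow by summation. ∎

### 4.1. A long-time Strichartz estimate

For $0<k\le1$, write $u=u^k+r$. By Minkowski's inequality, $\|r\|_{Y(I)}\le\sigma(k,|I|)$. By Lemma 3.3(d),
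$$
|V_h|\lesssim r^4+r(\cdot+h)^4+k^{-2}.
$$
Splitting $V_h$ at a suitable multiple of $k^{-2}$, we obtain
$$
V_h=V^\flat+V^\sharp,\qquad \|V^\flat\|_{L^\infty_{t,x}}\lesssim k^{-2},\qquad \|V^\sharp\|_{Z(I)}\lesssim\sigma(k,|I|)^4. \tag{4.1}
$$

**Proposition 4.3 (Long-time Strichartz estimate).** *For every $a>0$, we have $\sigma\big(k,a\log\frac1k\big)\to0$ as $k\to0$.*

*Proof.* Apply (2.3) to (3.5) and use (4.1). For $0<h,k\le1$ and every $T$, this gives
$$
\sigma(h,T)\le C\omega(h)+C\sigma(k,T)^4\sigma(h,T)+CTk^{-2}h. \tag{4.2}
$$
All terms are finite by Lemma 3.3(a).

Let $\eta>0$ satisfy $C\eta^4\le\frac12$. Choose $k_0\le\frac12$ such that
$$
\sigma(k_0,1)\le\eta,\qquad 8C(\omega(k_0)+k_0)\le\eta .
$$
Set $k_j=k_0^{3^j}$, and note that $4^jk_j\le k_0$. We claim that $\sigma(k_j,4^j)\le\eta$ for all $j$.

If this holds for some $j$, then (4.2) with $h=k_{j+1}$ and $k=k_j$ yields
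$$
\sigma(k_{j+1},4^j)\le2C\big(\omega(k_{j+1})+4^jk_j\big)\le\eta/4 .
$$
Covering an interval of length $4^{j+1}$ by four intervals of length $4^j$ closes the induction.

Finally, suppose $k_{j+1}<k\le k_j$ with $j$ large. Then $a\log\frac1k\le a3^{j+1}\log\frac1{k_0}\le4^j$. Hence $\sigma(k,a\log\frac1k)\le\eta$. ∎

### 4.2. A substitute for the sharp Huygens principle

Fix $R>R_0$. The outgoing and incoming spaces of Lax and Phillips are
$$
\mathcal D_\pm=\{f\in\mathcal H:\ S(\pm t)f=0\text{ on }B_{R+t}\text{ for all }t\ge0\}.
$$
The space $\mathcal D_\pm$ is invariant under $S(\pm t)$ for $t\ge0$. A wave that vanishes near $\Theta$ solves both the free and the Dirichlet problem. So the definition is unchanged if $S$ is replaced by $S_0$.

**Lemma 4.4.** *There are $C,c>0$, depending on $R$, with the following property. If $f\perp\mathcal D_-$ and $g\perp\mathcal D_+$, then*
$$
|\langle S(t)J_Lf,J_Lg\rangle|\le CLe^{-ct}\|f\|\|g\|\qquad\text{for all }t\ge6R+1,\ L\ge1 .
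$$

*Proof.* Let $v$ be the free wave with data $f$. Take $t>R$ and $\psi\in C_c^\infty(B_{t-R})$. By the sharp Huygens principle in $\mathbb R^3$, we have $S_0(-t)(0,\psi)\in\mathcal D_-$. Therefore $\int v_t(t)\psi\,dx=0$, that is, $v_t=0$ in the cone $|x|<t-R$. Since $\vec v(t)\rightharpoonup0$ as $t\to\infty$, the function $v$ itself vanishes there. Hence $S_0(2R)f\in\mathcal D_+$.

By finite speed of propagation, $z:=S(2R)f-S_0(2R)f$ is supported in $B_{3R}$. Arguing in the same way for $g$, we have
$$
S(2R)f=d+z,\qquad S(-2R)g=d'+z',\qquad d\in\mathcal D_+,\quad d'\in\mathcal D_- .
$$
Here $z,z'$ are supported in $B_{3R}$, with $\|z\|\le2\|f\|$ and $\|z'\|\le2\|g\|$.

Let $t\ge6R$. Then $S(t-2R)d\perp g$, and $S(4R-t)d'$ vanishes on $B_{3R}$. Consequently,
$$
\langle S(t)f,g\rangle=\langle S(t-2R)z,g\rangle=\langle S(t-4R)z,d'+z'\rangle=\langle S(t-4R)z,z'\rangle .
$$
Averaging this identity in $t$ gives, for $t\ge6R+1$,
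$$
\langle S(t)J_Lf,J_Lg\rangle=\langle S(t-4R)J_Lz,J_Lz'\rangle .
$$
Both $J_Lz$ and $J_Lz'$ are supported in $B_{3R+1}$. The lemma now follows from (D) and (2.2). ∎

### 4.3. The double Duhamel argument

*Proof of Proposition 4.2.* We may assume that $t=0$ and that $L$ is large. Write $w=w_h$ and $V=V_h$. Let $\eta>0$ be a small constant, independent of $L$ and $h$. Let $R=R(\eta)$, and let $c$ be as in Lemma 4.4. Set
$$
T=\tfrac2c\log L,\qquad k=L^{-1/30}.
$$
By Proposition 4.3, $\sigma(k,T)\le\eta$ for large $L$.

Divide $\mathbb R_+\times\Omega$ into
$$
\mathbf A=\{t\le T\},\qquad \mathbf B=\{t>T,\ |x|>R+t-T\},\qquad \mathbf C=\{t>T,\ |x|\le R+t-T\}.
$$
Insert their indicator functions in Lemma 3.3(c), and do the same for negative times. This gives
$$
\vec w(0)=A+B+C=A'+B'+C'.
$$
By Lemma 3.3(a,b), the integrals $A,B,A',B'$ converge absolutely and are $O(T)$. So the weak limits $C,C'$ exist and are also $O(T)$.

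Expand $\langle J_LC,J_LC'\rangle$ using $C=\vec w(0)-A-B$ and $C'=\vec w(0)-A'-B'$. By Cauchy–Schwarz,
$$
\|J_L\vec w(0)\|^2\lesssim\|J_L(A+B)\|^2+\|J_L(A'+B')\|^2+|\langle J_LC,J_LC'\rangle|. \tag{4.3}
$$

**Regions A and B.** With the splitting (4.1), put
$$
V_1=1_{\mathbf A}V^\sharp+1_{\mathbf B}V,\qquad G=-1_{\mathbf A}V^\flat w .
$$
Use (3.5), (4.1), and Lemma 3.3(b) for both $u$ and $u(\cdot+h)$. They give
$$
\|V_1\|_{Z(\mathbb R_+)}\lesssim\eta^4,\qquad \|G\|_{L^1L^2}\lesssim Tk^{-2}|h|\lesssim_\eta L^{1/12}|h| .
$$

Let $z$ solve $\Box z+V_1z=G$ with $\vec z(0)=\vec w(0)$. By uniqueness, $z=w$ on $\mathbf A$. For $t\ge T$, the difference $y=z-w$ has zero data at $T$ and solves
$$
\Box y+1_{\mathbf B}Vy=1_{\mathbf C}Vw .
$$
The solution of $\Box y=1_{\mathbf C}Vw$ with zero data vanishes on $\mathbf B$, so it solves this problem too. By uniqueness, $z=w$ on $\mathbf B$.

Thus $A+B=\int_0^\infty S(-t)(0,V_1z-G)\,dt$. Lemma 2.3 now gives
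$$
\|J_L(A+B)\|\le C_1\eta^4\|J_L\vec w(0)\|+C_\eta L^{1/12}|h|, \tag{4.4}
$$
with $C_1$ independent of $\eta$. The same bound holds for $A'+B'$.

**Region C.** If $d\in\mathcal D_+$, then $S(t-T)d$ vanishes almost everywhere on the slice of $\mathbf C$ at time $t$. Therefore
$$
\langle S(T)C,d\rangle=\lim_{\tau\to\infty}\int_T^\tau\big\langle(0,1_{\mathbf C}Vw),S(t-T)d\big\rangle\,dt=0 .
$$
So $S(T)C\perp\mathcal D_+$, and likewise $S(-T)C'\perp\mathcal D_-$. Lemma 4.4 with $t=2T$ yields
$$
|\langle J_LC,J_LC'\rangle|\lesssim_\eta Le^{-2cT}T^2\lesssim_\eta L^{-2}. \tag{4.5}
$$

Insert (4.4) and (4.5) into (4.3). Fixing $\eta$ small enough, we can absorb the first term of (4.4) into the left side. ∎

## 5. The solution far from the obstacle

The goal of this section is the following proposition.

**Proposition 5.1.** *There is a solution $u$ in $K$ with $u_t=0$ on $\mathbb R\times\{|x|>R_0+1\}$.*

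Throughout, $\theta$ is a smooth function that vanishes on $B_{R_0}$ and equals $1$ for $|x|\ge R_0+1$.

### 5.1. Spatial decay

We combine Kirchhoff's formula with the energy flux, in the manner of [Rau, St].

**Lemma 5.2.** *Solutions in $K$ satisfy $|u(t,x)|\lesssim\langle x\rangle^{-3/4}$.*

*Proof.* For fixed $(t,x)$, write $[u](y)=u(t-|x-y|,y)$. Let $\eta$ be small and $R=R(\eta)$. We first show that
$$
\|[u]\|_{L^6(|y|>3R)}+\big\||x-y|^{-1}[u]\big\|_{L^2(|y|>3R)}\lesssim\eta. \tag{5.1}
$$
Let $t_*=t-|x|$. On the backward cone $s=t-|x-y|$ we have $|s-t_*|\le|y|$. So the part of this cone where $|y|>3R$ is covered by the two open sets $\{|y|>R+|s-t_*\pm2R|\}$.

On each of these sets, $u$ agrees with a function $v$ as in Lemma 3.3(b). For a spacetime mollification $v_\epsilon$ of $v$, the energy flux inequality gives $\|[v_\epsilon]\|_{\dot H^1(\mathbb R^3)}\lesssim\eta$. Apply the Sobolev and Hardy inequalities and let $\epsilon\to0$. Since $u$ is continuous, Fatou's lemma gives (5.1).

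By Hölder's inequality, (5.1) implies
$$
\int_{|y|>3R}\frac{[u]^4}{|x-y|}\,dy\lesssim\eta^4,\qquad \int_{3R<|y|<|x|/2}\frac{[u]^4}{|y|^{3/4}}\,dy\lesssim\eta^4|x|^{1/4}. \tag{5.2}
$$

Now consider, on $\mathbb R^{1+3}$,
$$
H:=\Box(\theta u)=-\theta u^5-2\nabla\theta\cdot\nabla u-u\Delta\theta .
$$
Proposition 4.1 bounds $u$ in $L^\infty_{t,x}$ and $\nabla u$ in $C_t^{3/4}L^2_x$. On a bounded interval $I$, the latter space embeds in $L^2_xH^{2/3}_t$, and hence in $L^2_xL^\infty_t$. Therefore $\sup_{s\in I}|H(s,\cdot)|$ is bounded in $L^2(B_{3R})$, uniformly over $|I|\le6R$. By Cauchy–Schwarz,
$$
\int_{|y|\le3R}\frac{|[H]|}{|x-y|}\,dy\lesssim_R\langle x\rangle^{-1}. \tag{5.3}
$$

The trajectory of $\theta\vec u$ is pre-compact, so $S_0(t-\tau)\theta\vec u(\tau)\rightharpoonup0$ as $\tau\to-\infty$. Start Kirchhoff's formula at time $\tau$ and pass to the limit, using (5.2), (5.3) and the boundedness of $u$. For almost every $(t,x)$ we obtain
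$$
\theta u(t,x)=\frac1{4\pi}\int\frac{[H](y)}{|x-y|}\,dy .
$$

For $\Lambda\ge1$, let $m(x)=\min(\langle x\rangle,\Lambda)^{3/4}$ and $M=\|mu\|_{L^\infty_{t,x}}<\infty$. If $|y|\ge|x|/2$, then $m(x)\le2m(y)$. If $|y|<|x|/2$, then
$$
\frac{m(x)}{m(y)|x-y|}\lesssim|x|^{-1/4}|y|^{-3/4}.
$$
So (5.2) and (5.3) give $M\le C_R+C\eta^4M$, with constants independent of $\Lambda$. Fix $\eta$ small and let $\Lambda\to\infty$. ∎

### 5.2. A Carleman estimate

Write $r=|x|$ and $\psi(r)=\log r+\frac1r$. This function is strictly increasing for $r>1$.

**Lemma 5.3.** *Let $\Gamma$ be a bounded self-adjoint operator with bounded inverse on a Hilbert space $\mathfrak h$. Suppose that $f\in H^1(\mathbb R^3;\mathfrak h)$ vanishes on $B_4$, and that $F=(\Delta+\Gamma^2)f\in L^2$. Then for all $\tau\ge1$,*
$$
\tau^3\int e^{2\tau\psi}r^{-3}|f|^2\,dx\le\int e^{2\tau\psi}r^2|F|^2\,dx .
$$

*Proof.* We may assume that the right side is finite. By orthogonality, we may also assume that $f=r^{-1}y(r)Y_\ell$ for a normalized spherical harmonic $Y_\ell$. Then $y,y'\in L^2(dr)$, and
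$$
y''+\Gamma^2y-\ell(\ell+1)r^{-2}y=g,\qquad \int r^{2\tau+2}|g|^2\,dr<\infty .
$$

We first reduce to compact support. In this paragraph, constants may depend on $\Gamma,\ell,\tau$. The function $\beta=(|y'|^2+|\Gamma y|^2)^{1/2}$ lies in $L^2$ and satisfies $|\beta'|\le|g|+Cr^{-2}\beta$. Gronwall's inequality from infinity gives $\beta(r)\lesssim\int_r^\infty|g|$. By Hardy's inequality, $\int r^{2\tau}\beta^2\,dr<\infty$. Cutting $y$ off at $r\simeq n$ creates an error $O(n^{-1}\beta)$ supported where $r\simeq n$. This error tends to zero in $L^2(r^{2\tau+2}dr)$ as $n\to\infty$. So we may assume that $y$ has compact support.

Put $r=e^s$, $\phi(s)=\tau(s+e^{-s})$ and $v=e^\phi r^{-1/2}y$. With primes now denoting $\partial_s$,
$$
e^\phi r^{3/2}g=(v''+qv)-(2\phi'v'+\phi''v),\qquad q=\phi'^2+e^{2s}\Gamma^2-(\ell+\tfrac12)^2 .
$$
Square this, keep only the cross term, and integrate by parts. We get
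$$
\int e^{2\phi}r^3|g|^2\,ds\ge\int4\phi''|v'|^2-\phi''''|v|^2+2\phi'(q'v,v)_{\mathfrak h}\,ds .
$$
Here $q'\ge2\phi'\phi''$ and $\phi''=\phi''''=\tau e^{-s}$. Moreover, $\phi'\ge\frac34\tau$ on the support of $v$. So the right side is at least $\tau^3\int e^{-s}|v|^2\,ds$. Returning to the variable $r$ gives the claim. ∎

### 5.3. Proof of Proposition 5.1

By the Krylov–Bogolyubov theorem, $K$ carries a probability measure $\mu$ that is invariant under $\Phi_t$. Composition with $\Phi_t$ is a strongly continuous unitary group on $L^2(K,\mu;\mathbb C)$. We write it as $e^{it\Gamma}$, with $\Gamma$ self-adjoint.

Fix $h\in(0,1]$. Regard $u(0,x)$, $w_h(0,x)$ and $V_h(0,x)$ as functions of the datum $\vec u(0)\in K$, and call them $U(x)$, $W(x)$ and $\mathcal V(x)$. They have the following properties.

- By (3.5), $W\in H^1(\Omega;L^2(\mu))$.
- By Lemma 5.2, $\|\mathcal V(x)\|_{L^\infty(\mu)}\lesssim\langle x\rangle^{-3}$.
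- Since $W=(e^{ih\Gamma}-1)U$, we have $W(x)\perp\ker\Gamma$.

Let $\zeta\in C_c^\infty(\mathbb R\setminus\{0\})$ with $0\le\zeta\le1$, and write $\zeta(\lambda)=\int\check\zeta(t)e^{it\lambda}dt$. Integrating (3.5) against $\check\zeta(t)$ gives
$$
(\Delta+\Gamma^2)\zeta(\Gamma)W=\zeta(\Gamma)(\mathcal VW).
$$
So $f=\theta W$ satisfies $(\Delta+\Gamma^2)\zeta(\Gamma)f=\zeta(\Gamma)F$, where $F=\mathcal Vf+[\Delta,\theta]W$. The commutator term lies in $L^2$ and is supported in $R_0\le r\le R_0+1$.

Apply Lemma 5.3 on the spectral subspace of $\Gamma$ associated with $\operatorname{supp}\zeta$. Then let $\zeta$ increase to the indicator of $\mathbb R\setminus\{0\}$. Since $f(x)\perp\ker\Gamma$, we obtain
$$
\tau^3\int e^{2\tau\psi}r^{-3}|f|^2\,dx\le C\int e^{2\tau\psi}r^{-4}|f|^2\,dx+Ce^{2\tau\psi(R_0+1)}, \tag{5.4}
$$
with $C$ independent of $\tau\ge1$.

The left side is finite for $\tau=\frac32$. If it is finite for some $\tau$, then the right side is finite for $\tau+\frac12$. Hence both sides are finite for every $\tau$. For large $\tau$, we absorb the first term on the right. Letting $\tau\to\infty$ then shows that $f=0$ for $r>R_0+1$.

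Thus $\|w_h(0)\|_{L^2(|x|>R_0+1)}$ vanishes $\mu$-almost everywhere. It is a continuous function on $K$, so it vanishes on $\operatorname{supp}\mu$. This holds for every $h\in(0,1]$, and $\operatorname{supp}\mu$ is nonempty and invariant. Any solution with data in $\operatorname{supp}\mu$ therefore has the required property. ∎

## 6. Analyticity in time and rigidity

Let $u$ be the solution given by Proposition 5.1, and set $\Omega'=\Omega\cap B_{R_0+2}$. The last ingredient is the following.

**Proposition 6.1.** *For some $\delta_0>0$, the map $t\mapsto u(t)\in H^2(\Omega')$ extends holomorphically to the strip $|\operatorname{Im}t|<\delta_0$.*

*Proof of Theorem 1.2, assuming Proposition 6.1.* Fix $t_0\in\mathbb R$ and set $\Psi(s,x)=u_t(t_0+is,x)$. Differentiate (1.1) in time and continue analytically. This gives the elliptic equation
$$
(\partial_s^2+\Delta)\Psi=5u(t_0+is,x)^4\,\Psi .
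$$
The potential is locally bounded, since $H^2(\Omega')\subset L^\infty$.

By analytic continuation, $\Psi=0$ for $|x|>R_0+1$. Extend it by zero to the connected set $(-\delta_0,\delta_0)\times\Omega$. An $H^1_{\rm loc}$ solution of such an equation that vanishes on an open set vanishes identically [Hö, Theorem 17.2.6]. So $u_t(t_0)=0$ for every $t_0$.

It follows that $\Delta u=u^5$. Testing with $u$ gives $\int|\nabla u|^2+u^6=0$. Hence $0\in K$. Since the energy is constant on $K$, we conclude that $u_c\equiv0$. ∎

### 6.1. An estimate for confined waves

For waves that stay in a fixed ball, the loss in (D) can be paid for with a small amount of regularity in time. The Hölder norms below are taken over $\mathbb R$ and include the supremum norm.

**Lemma 6.2.** *Let $\vec z:\mathbb R\to\mathcal H$ be bounded and continuous, and supported in $|x|\le R_0+1$. If $\Box z=F$, then*
$$
\sup_t\|\vec z(t)\|\lesssim\|F\|_{C_t^{1/4}L^2_x}.
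$$

*Proof.* Denote the two sides by $M$ and $b$. Write $z$ as the sum of $z^1$ and the pieces $z^{h/2}-z^h$, for $h=1,\frac12,\frac14,\dots$. Each piece $y$ satisfies
$$
\|\Box y\|_{L^\infty L^2}\lesssim h^{1/4}b,\qquad \|\vec y\|+\|\mathcal A\vec y\|\lesssim h^{-1}M+b,
$$
where we take $h=1$ for $z^1$.

Apply Duhamel's formula on $[t-T,t]$. Since $\vec y$ is supported in $B_{R_0+2}$ at all times, (D) gives
$$
\|\vec y(t)\|\lesssim e^{-cT}(h^{-1}M+b)+Th^{1/4}b .
$$
Take $T=T_0+\frac2c\log\frac1h$ and sum over the pieces. We obtain $M\le Ce^{-cT_0}M+C_{T_0}b$. Choosing $T_0$ large proves the lemma. ∎

### 6.2. Proof of Proposition 6.1

Let $\mathcal X$ be the space of functions $f$ with $\partial_t^jf\in L^\infty(\mathbb R;H^{2-j}(\Omega'))$ for $j=0,1,2$. It is an algebra, because $H^2\subset L^\infty$ and $H^1\subset L^4$. We normalize its norm so that $\|fg\|_{\mathcal X}\le\|f\|_{\mathcal X}\|g\|_{\mathcal X}$.

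*Step 1: $u\in\mathcal X$.* By Proposition 4.1, $\partial_t(u^5)=5u^4u_t$ belongs to $C_t^{1/4}L^2_x$. The difference quotients $w_h/h$ are supported in $|x|\le R_0+1$. Applying Lemma 6.2 to them gives $\partial_t\vec u\in L^\infty\mathcal H$. Then $\Delta u=u_{tt}+u^5\in L^\infty L^2$, and elliptic regularity gives $u\in\mathcal X$.

*Step 2: a linear estimate.* Suppose that $z\in\mathcal X$ vanishes on $\partial\Omega$ and for $|x|>R_0+1$, and that $F=\Box z\in\mathcal X$. Apply Lemma 6.2 to $z$ and to its difference quotients, and then use elliptic regularity. This gives
$$
\|z\|_{\mathcal X}\lesssim\|F\|_{C^{1/4}L^2}+\|\partial_tF\|_{C^{1/4}L^2}.
$$
Interpolation in time then shows that, for every $\delta>0$,
$$
\|z\|_{\mathcal X}\le\delta\|F\|_{\mathcal X}+C_\delta\|F\|_{L^\infty L^2}. \tag{6.1}
$$
We fix $\delta$ so that $5\delta\|u\|_{\mathcal X}^4\le\frac12$.

*Step 3: smoothness.* Let $n\ge1$, and suppose that $\partial_t^ju\in\mathcal X$ for $j\le n-1$. Let $z$ be a difference quotient of $\partial_t^{n-1}u$. Then $F=\Box z$ is the corresponding difference quotient of $-\partial_t^{n-1}(u^5)$. By the Leibniz rule, uniformly in the step size,
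$$
\|F\|_{\mathcal X}\le5\|u\|_{\mathcal X}^4\|z\|_{\mathcal X}+C_n,\qquad \|F\|_{L^\infty L^2}\lesssim\|\partial_t^{n-1}(u^5)\|_{\mathcal X}.
$$
By (6.1), these difference quotients are bounded in $\mathcal X$. So $\partial_t^nu\in\mathcal X$.

*Step 4: analyticity.* Set
$$
a_n=\|\partial_t^nu\|_{\mathcal X},\qquad p_n=\sum_{n_1+\dots+n_5=n}\frac{n!}{n_1!\cdots n_5!}\,a_{n_1}\cdots a_{n_5}.
$$
Applying (6.1) to $z=\partial_t^nu$ gives
$$
a_n\le\delta p_n+Cp_{n-1},\qquad n\ge1, \tag{6.2}
$$
with $C$ independent of $n$.

Let $y$ solve the ordinary differential equation
$$
y'=\delta(y^5)'+Cy^5,\qquad y(0)=a_0 .
$$
Since $1-5\delta a_0^4\ge\frac12$, this solution is analytic near $0$. Its derivatives at $0$ satisfy (6.2) with equality. The quantity $p_n-5a_0^4a_n$ is a polynomial in $a_0,\dots,a_{n-1}$ with nonnegative coefficients. By induction,
$$
a_n\le y^{(n)}(0)\le C_2^{\,n+1}n!
$$
for some $C_2$. These bounds are uniform in time, so the Taylor series of $u$ defines the required extension. This proves Proposition 6.1, and with it Theorems 1.2 and 1.1. ∎
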